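# Some surgeries spare no surface subgroup

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that almost every closed geodesic in a closed hyperbolic 3-manifold meets every $\pi_1$-injective surface. The least number of intersections is asymptotically proportional to the least area of the surface, uniformly over all surfaces. Consequently, when the geodesic is drilled out and filled in again, the only finitely generated subgroups which survive are free.

**Keywords:** Dehn surgery, surface subgroups, least area surfaces

## 1 Introduction

One way to find a surface subgroup in a closed hyperbolic 3-manifold $N$ is to write $N$ as a Dehn filling of a cusped manifold $M$, and to look for a surface in $M$ which stays $\pi_1$-injective after the filling. Cooper and Long [CL] showed that, for fixed $M$, this succeeds for all but finitely many slopes; see also [Li], [Ba] and [MZ]. It is now known that every $N$ contains surface subgroups [KM] and is virtually Haken [A]. It is therefore natural to ask whether some surface survives every hyperbolic filling, at least when the core of the filling is a geodesic. We show that, for fixed $N$, this almost never happens.

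**Theorem 1.1.** *Let $N$ be a closed orientable hyperbolic 3-manifold.*

*Then almost every closed geodesic $K\subset N$ is a knot with hyperbolic complement, such that every finitely generated subgroup of $\pi_1(N-K)$ which injects into $\pi_1(N)$ is free.*

Here "almost every" means that the proportion among primitive closed geodesics of length at most $T$ tends to one as $T\to\infty$. Free subgroups of $\pi_1(N)$ always lift to $\pi_1(N-K)$, so the theorem says exactly which finitely generated subgroups lift.

The reason is a sharp count of intersections. An *essential surface* is a $\pi_1$-injective map $f\colon S\to N$, where $S$ is closed and orientable of genus $g\ge2$. Let $A(f)$ be the least area of a smooth map homotopic to $f$. A *geodesic link* $L$ is a nonempty finite union of disjoint simple closed geodesics. Put
$$\rho(L)=\frac{\operatorname{length}(L)}{\operatorname{vol}(N)},\qquad i(f,L)=\min \#\,f_1^{-1}(L),$$
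where $f_1$ runs over the smooth maps homotopic to $f$ and transverse to $L$.

A sequence of links *equidistributes* if the normalised length measures on their unit tangent vectors, taken in both directions, converge weakly to normalised Liouville measure. A link is *$\epsilon$-dense* if its unit tangent vectors are $\epsilon$-dense in the unit tangent bundle.

**Theorem 1.2.** *(1) Suppose that the geodesic links $L_k$ equidistribute in $N$. Then, as $k\to\infty$,*
$$i(f,L_k)=\bigl(\tfrac12+o(1)\bigr)\,\rho(L_k)\,A(f),$$
*uniformly over all essential surfaces $f$ of all genera.*

*(2) For each $C$ there is an $\epsilon>0$ with the following property. If $L$ is an $\epsilon$-dense geodesic link in any closed orientable hyperbolic 3-manifold, then $i(f,L)\ge C(g-1)$ for every essential surface $f$ of genus $g$.*

Part (1) is a three-dimensional counterpart of the fact, due to Thurston and Bonahon [Bo], that length on a hyperbolic surface is intersection number with a random geodesic. In dimension two only homotopy classes matter. Here the isotopy class of the link is what matters. For example, if $f$ is the fibre of a fibration of $N$, then almost every closed geodesic can be homotoped to meet it in $o(\text{length})$ points.

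*Proof of 1.1 from 1.2.* Almost every closed geodesic is simple, by [HY]; see also [LM]. The complement of a simple closed geodesic is hyperbolic [Sa]. Closed geodesics equidistribute on average [Bw], and Liouville measure is ergodic, hence extremal among invariant probability measures. So almost every closed geodesic has its length measure in any given neighbourhood of Liouville measure. By either part of 1.2, almost every $K$ meets every essential surface.

Fix such a $K$, and suppose that a finitely generated subgroup $H\le\pi_1(N-K)$ injects into $\pi_1(N)$ and is not free. Passing to a free factor, we may assume that $H$ is freely indecomposable and not cyclic. The corresponding cover of $N-K$ is irreducible and noncompact. It therefore has a compact core [Sc] whose boundary is nonempty and contains no spheres. By the loop theorem, each boundary component is $\pi_1$-injective in the core, and so in $N$. It is not a torus, since $N$ is closed and hyperbolic. This is an essential surface which misses $K$, a contradiction. ∎

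Here is the plan of the proof of 1.2. The upper bound is Crofton's formula applied to a least area surface. The difficulty with the lower bound is that a surface might avoid $L$ by winding between its strands, at an unlimited cost in area. To control this, we regard $L$ as a branch locus of order two and the intersection points as cone points, and minimise energy in the branched cover. The usual Gauss–Bonnet estimate allows extra area for each cone point. A local computation shows that none is needed, so the minimiser is 1-Lipschitz for a hyperbolic metric on the *closed* surface, however complicated $L$ may be. Linking numbers of small circles then count the cone points.

The closest earlier results known to us concern the filling links of Freedman and Krushkal [FK], which Leininger and Wu [LW] constructed in every closed orientable 3-manifold. Those links are built for the purpose, and the filling condition concerns graphs of bounded rank. The analysis below uses the method of Schoen–Yau [SY] and Sacks–Uhlenbeck [SU], in branched covers like those of Gromov and Thurston [GT].

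We do not settle the two larger questions behind [CL]: whether every closed hyperbolic 3-manifold contains an essential surface without triple points, and whether large injectivity radius forces the Haken property.

## 2 The proof of 1.2

Write $N=\mathbf H^3/\Gamma$. For a geodesic link $L$, let $\mathcal L$ be the set of lines in $\mathbf H^3$ which cover it. These lines are pairwise disjoint. Write $|S|=4\pi(g-1)$ for the area of a hyperbolic metric on $S$.

### 2.1 Least area surfaces

Every essential surface $f$ is homotopic to a least area immersion, which is conformal and harmonic for some hyperbolic metric on $S$; see [SY], [SU], [FHS]. The stability inequality and the Gauss–Bonnet theorem give Uhlenbeck's estimate (see [Ha])
$$\tfrac12|S|\le A(f)\le |S|. \tag{1}$$

We need a weak form of the Ahlfors–Schwarz lemma. Its hypothesis says that the metric $e^{2\psi}\sigma$ has curvature at most $-1$.

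**Lemma 2.1.** *Let $\sigma$ be a hyperbolic metric on $S$. Suppose that $\psi$ is integrable and bounded above, and that $\Delta_\sigma\psi\ge e^{2\psi}-1$ as distributions.*

*Then $\psi\le0$ almost everywhere.*

*Proof.* We have $\Delta_\sigma\psi\ge2\psi$. Given a smooth function $\eta\ge0$, solve $(2-\Delta_\sigma)\xi=\eta$. The maximum principle gives $\xi\ge0$, so $\int\psi\eta=\int\psi\,(2-\Delta_\sigma)\xi\le0$. ∎

By the Gauss equation, the lemma applies to the metric induced by a least area immersion. Such an immersion is therefore 1-Lipschitz for its conformal hyperbolic metric.

### 2.2 The space of lines

Let $\nu$ be the isometry-invariant measure on the space of unoriented lines in $\mathbf H^3$, normalised so that $\int\operatorname{length}(\ell\cap B)\,d\nu(\ell)=\operatorname{vol}(B)$ for every ball $B$. The mean of $|\cos\theta|$ over the unit sphere is $1/2$. This gives Crofton's formula: the lines which meet a planar convex region of area $a$ have measure $a/2$. The lines which meet a ball of radius $r\le1$ have measure $O(r^2)$.

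Given links $L_k$, write $\rho_k=\rho(L_k)$.

**Lemma 2.2.** *Let $b_k$ be any isometries of $\mathbf H^3$.*

*(1) If the $L_k$ equidistribute in $N$, then for every open set $U$ of lines and every compact set $Q$ of lines,*
$$\liminf\frac{\#(b_k\mathcal L_k\cap U)}{\rho_k}\ge\nu(U),\qquad \limsup\frac{\#(b_k\mathcal L_k\cap Q)}{\rho_k}\le\nu(Q).$$

*(2) If $L_k\subset N_k$ is $\epsilon_k$-dense and $\epsilon_k\to0$, then $\#(b_k\mathcal L_k\cap U)\to\infty$ for every nonempty open set $U$.*

*Proof.* For (1), it suffices to show that the counting measures, divided by $\rho_k$, converge to $\nu$ on compactly supported continuous functions. Any such function is obtained by integrating along lines a compactly supported continuous function on the unit tangent bundle. So when $b_k=1$ the assertion is equidistribution, lifted to $\mathbf H^3$. In general, $\mathcal L_k$ is invariant under the cocompact group $\Gamma$, so we may take the $b_k$ in a compact set. Now pass to convergent subsequences and use the invariance of $\nu$.

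For (2), choose any finite number of disjoint nonempty open subsets of $U$. For large $k$, each contains a line of $b_k\mathcal L_k$. ∎

### 2.3 The upper bound

**Proposition 2.3.** *If the $L_k$ equidistribute in $N$, then $i(f,L_k)\le(\frac12+o(1))\rho_kA(f)$, uniformly in $f$.*

*Proof.* Take $f$ to be of least area, with conformal hyperbolic metric $\sigma$. Since $f$ is 1-Lipschitz and $\pi_1$-injective, the injectivity radius of $\sigma$ is at least that of $N$. Since $f$ is also harmonic, interior elliptic estimates in the universal covers bound its second derivatives by a universal constant.

Fix $t>0$, small compared with the injectivity radius of $N$. A Delaunay triangulation of a maximal $t$-separated set in $(S,\sigma)$ has edges of length at most $2t$ and has $O(|S|/t^2)$ triangles. Straighten $f$ on each triangle, keeping its values at the vertices. By Taylor's theorem, this changes the area of each image triangle by $O(t^3)$. So the straight triangles have total area at most $A(f)+O(t)|S|$.

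For large $k$, every geodesic triangle $T\subset\mathbf H^3$ of diameter at most $3t$ meets at most
$$\rho_k\bigl(\tfrac12\operatorname{area}(T)+t^3\bigr)$$
lines of $\mathcal L_k$. If not, move a sequence of counterexamples by isometries so that a subsequence converges to a possibly degenerate triangle. Lemma 2.2, applied to a small compact neighbourhood of the set of lines meeting the limit, contradicts Crofton's formula.

Perturb the vertices so that the straight triangles are nondegenerate and their edges miss $L_k$. Each line of $\mathcal L_k$ now meets each lifted triangle at most once, transversely. Smoothing along the edges and summing gives
$$i(f,L_k)\le\rho_k\bigl(\tfrac12A(f)+O(t)|S|\bigr).$$
Neither the implied constant nor the threshold for $k$ depends on $f$. Since $t$ is arbitrary, the result follows from (1). ∎

### 2.4 The lower bound

Call a line *odd* for a loop in $\mathbf H^3$ if it misses the loop and has odd linking number with it. The following statement is the main step. Its proof occupies Section 2.5.

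**Theorem 2.4.** *Let $f\colon S\to N$ be an essential surface and $L$ a geodesic link.*

*Then there are a hyperbolic metric $\sigma$ on $S$, a 1-Lipschitz map $F\colon(S,\sigma)\to N$ homotopic to $f$, and a set $P\subset S$ with $\#P\le i(f,L)$, having the following property. Let $\widetilde F\colon\mathbf H^2\to\mathbf H^3$ be a lift of $F$, and let $\widetilde P$ be the preimage of $P$. For every round disc $D\subset\mathbf H^2$ whose boundary misses $\widetilde P$,*
$$\#\{\ell\in\mathcal L:\ell\text{ is odd for }\widetilde F|\partial D\}\le\#(\widetilde P\cap D).$$

Take any sequence of essential surfaces $f_k\colon S_k\to N_k$ and geodesic links $L_k\subset N_k$. Let $\sigma_k$, $F_k$ and $P_k$ be given by 2.4. The genera need not be bounded, so we look at each surface from a random base point, as in [BS].

Fix base points in $\mathbf H^2$ and $\mathbf H^3$, both called $o$. Let $\mathcal F$ be the space of 1-Lipschitz maps $(\mathbf H^2,o)\to(\mathbf H^3,o)$. It is compact and metrisable in the topology of locally uniform convergence.

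A unit tangent vector of $(S_k,\sigma_k)$, chosen by Liouville measure and lifted, determines an orientation preserving isometry $a_k$ of $\mathbf H^2$. Choose $b_k$ uniformly among the orientation preserving isometries of $\mathbf H^3$ which take $\widetilde F_ka_k(o)$ to $o$. This gives a random element
$$\Phi_k=b_k\widetilde F_ka_k\in\mathcal F.$$
Pass to a subsequence along which the laws of the $\Phi_k$ converge. By Skorokhod's theorem we may make all the choices on one probability space, so that $\Phi_k\to\Phi$ almost surely.

**Lemma 2.5.** *Almost surely $\Phi$ is differentiable at $o$. Its area Jacobian $J(\Phi)$ at $o$ satisfies*
$$\mathbf E\,J(\Phi)\ge\limsup\frac{A(f_k)}{|S_k|}\ge\frac12 .$$

*Proof.* The quotient $\mathcal F/SO(3)$ is the space of all 1-Lipschitz maps $\mathbf H^2\to\mathbf H^3$, up to orientation preserving isometries of the target. The group $PSL(2,\mathbf R)$ acts on it continuously by precomposition. The law of $\Phi_k$ in this quotient is the image of normalised Haar measure on $\pi_1(S_k)\backslash PSL(2,\mathbf R)$. It is therefore invariant, and so is the law of $\Phi$. The theorems of Rademacher and Fubini give the first assertion.

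For the second, we smooth. Let $\beta_t(x,y)=c_t\beta(d(x,y)/t)$, where $\beta$ is a fixed nonnegative smooth bump function, supported in $[0,1]$ and constant near zero, and $c_t$ makes the integral in $y$ equal to one. Use the hyperboloid model of $\mathbf H^3$. For a 1-Lipschitz map $\Psi$, let $\Psi^t(x)$ be the radial projection to the hyperboloid of
$$\int\beta_t(x,y)\Psi(y)\,dy .$$
The map $\Psi^t$ is smooth, and its construction commutes with isometries of the domain and of the target. The derivative of the integral at $o$ is
$$\int d_x\beta_t(o,y)\,\bigl(\Psi(y)-\Psi(o)\bigr)\,dy .$$
It follows that $J(\Psi^t)$ is continuous in $\Psi\in\mathcal F$, and is bounded independently of $\Psi$ and of $t\le1$. It also follows that $J(\Psi^t)\to J(\Psi)$ as $t\to0$ whenever $\Psi$ is differentiable at $o$.

The smoothing of $\widetilde F_k$ descends to a smooth map homotopic to $f_k$, whose area is $|S_k|\,\mathbf E\,J(\Phi_k^t)$. Hence $A(f_k)/|S_k|\le\mathbf E\,J(\Phi_k^t)$. Let $k\to\infty$ and then $t\to0$, using dominated convergence both times. The last inequality of the lemma is (1). ∎

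Let $D_t\subset\mathbf H^2$ be the disc of radius $t$ about $o$, and let $|D_t|$ be its area. For $\Psi\in\mathcal F$, let $O_t(\Psi)$ be the set of lines which are odd for $\Psi|\partial D_t$. The condition $\ell\in O_t(\Psi)$ is open in the pair $(\ell,\Psi)$.

**Lemma 2.6.** *If $\Psi$ is differentiable at $o$, then*
$$\liminf_{t\to0}\frac{\nu(O_t(\Psi))}{|D_t|}\ge\frac{J(\Psi)}2 .$$

*Proof.* We may assume that $J(\Psi)>0$. Fix $\delta>0$. For small $t$, the loop $\Psi|\partial D_t$ is pointwise within $\delta t$ of the boundary, traversed once, of the planar convex region $\exp\circ\, d\Psi\circ\exp^{-1}(D_t)$. This region has area $(J(\Psi)+o(1))|D_t|$.

A line which meets the region and stays more than $\delta t$ from its boundary belongs to $O_t(\Psi)$. The $\delta t$-neighbourhood of the boundary is covered by $O(1/\delta)$ balls of radius $2\delta t$, so the lines which meet it have measure $O(\delta t^2)$. Apply Crofton's formula and let $\delta\to0$. ∎

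*Proof of 1.2.* The expected number of points of $\widetilde P_k$ in the disc $a_k(D_t)$ is $\#P_k\,|D_t|/|S_k|$, and almost surely there are none on its boundary. So 2.4 gives
$$\frac{i(f_k,L_k)}{|S_k|}\ge\frac{\mathbf E\,\#\bigl(b_k\mathcal L_k\cap O_t(\Phi_k)\bigr)}{|D_t|}. \tag{2}$$
Almost surely, every open set with compact closure in $O_t(\Phi)$ lies in $O_t(\Phi_k)$ for all large $k$.

Suppose first that $N_k=N$ and the $L_k$ equidistribute. Then (2), Lemma 2.2(1) and Fatou's lemma give
$$\liminf\frac{i(f_k,L_k)}{\rho_k|S_k|}\ge\frac{\mathbf E\,\nu(O_t(\Phi))}{|D_t|}.$$
Let $t\to0$. By 2.6, Fatou's lemma and 2.5,
$$\liminf\frac{i(f_k,L_k)}{\rho_k|S_k|}\ge\frac12\,\mathbf E\,J(\Phi)\ge\frac12\limsup\frac{A(f_k)}{|S_k|}.$$
This holds along a subsequence of any subsequence, for any choice of the $f_k$. Together with (1), it gives the uniform lower bound in part (1). The upper bound is 2.3.

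If part (2) failed, there would be $1/k$-dense links $L_k\subset N_k$ and surfaces $f_k$ for which the left side of (2) is bounded. By 2.5 and 2.6, there is a $t$ for which $O_t(\Phi)$ is nonempty with positive probability. By Lemma 2.2(2) and Fatou's lemma, the right side of (2) then tends to infinity. This is a contradiction. ∎

### 2.5 The proof of Theorem 2.4

Let $G$ be the quotient of $\pi_1(N-L)$ by the normal closure of the squares of the meridians. Let $R$ be the kernel of $G\to\Gamma$. Thus $R$ is the fundamental group of the complement of $\mathcal L$ in $\mathbf H^3$, with the squares of all meridians killed. For each $\ell\in\mathcal L$, linking number modulo two defines a homomorphism
$$w_\ell\colon R\to\mathbf Z/2,$$
which is nonzero on the meridians of $\ell$ and zero on those of the other lines. In particular, meridians have order exactly two in $G$. We call their conjugates *half turns*.

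Let $X$ be the metric completion of the cover of $N-L$ with group $G$. It is simply connected and locally compact. It is hyperbolic except along disjoint lines, where the cone angle is $4\pi$. By the link condition and the Cartan–Hadamard theorem, $X$ is CAT($-1$); see [BH, Chapters II.4 and II.5].

The group $G$ acts properly and cocompactly on $X$, and the projection $q\colon X\to X/R=\mathbf H^3$ is 1-Lipschitz. An element of finite order fixes a point, so it is trivial or a half turn. The elements of infinite order have translation length at least some $\tau>0$.

For a finite set $P\subset S$, let $\Lambda_P$ be the fundamental group of the orbifold with underlying surface $S$ and cone points of order two at $P$. Call $\phi\colon\Lambda_P\to G$ *admissible* if it sends the loop around each cone point to a half turn, and induces $f_*\colon\pi_1(S)\to\Gamma$ up to conjugacy. A map homotopic to $f$ and transverse to $L$ gives an admissible homomorphism, with $P$ the preimage of $L$.

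Choose $P$ and an admissible $\phi$ with $\#P$ as small as possible, and write $\Lambda=\Lambda_P$. Then $\#P\le i(f,L)$.

**Lemma 2.7.** *Suppose that $c\subset S-P$ is a simple closed curve which bounds no disc containing at most one point of $P$.*

*Then $\phi(c)$ has infinite order.*

*Proof.* If $c$ is essential in $S$, its image in $\Gamma$ already has infinite order. Otherwise $c$ bounds a disc containing at least two points of $P$. If $\phi(c)$ had finite order, it would be trivial or a half turn. We could then replace the disc by one with no cone point or with one cone point, keeping $\phi$ on its complement. The result would be admissible, contrary to the choice of $P$. ∎

Let $Z$ be the universal cover of the orbifold, with a smooth $\Lambda$-invariant metric. We use the following facts about maps of least energy from a surface into $X$.

- **(H1)** A map of finite energy has a pull-back tensor, whose trace integrates to its energy. A locally minimising map is locally Lipschitz, with constant controlled by its energy and the geometry of the domain. For a free cocompact action on the domain, the equivariant problem has a uniformly Lipschitz minimising sequence. See [KS, Sections 2.3–2.6].

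- **(H2)** A nonconstant locally minimising map $u$ of a connected surface is constant on no open set. At the centre of a conformal coordinate disc it has an *order* $\alpha\ge1$, and its energy on $\{|z|<r\}$ is $O(r^{2\alpha})$. A sequence of rescalings of $u$ converges locally uniformly, with locally uniform Lipschitz bounds, to a nonconstant minimising map into the tangent cone at $u(0)$ which is homogeneous of degree $\alpha$. See [GS, Sections 2 and 3].

- **(H3)** Suppose also that $u$ is weakly conformal, so that its pull-back tensor is $\lambda|dz|^2$. Since $X$ is CAT($-1$), we have $\Delta\log\lambda\ge2\lambda$ as distributions. In particular, $\log\lambda$ may be taken to be subharmonic. This is a theorem of Mese [Me].

**Lemma 2.8.** *For some $\Lambda$-invariant metric on $Z$, there is a $\phi$-equivariant map $u\colon Z\to X$ which is locally minimising and weakly conformal.*

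*Proof.* We follow [SY]. First fix the metric, and take a torsion-free normal subgroup of finite index in $\Lambda$. By (H1) there is a uniformly Lipschitz minimising sequence for this subgroup. Translate its members by elements of $G$ so that they send a base point into a fixed compact set. The generators then move that image point a bounded distance, so only finitely many conjugates of the homomorphism occur. Passing to a subsequence and conjugating back, the Arzelà–Ascoli theorem gives a minimiser.

The centre of mass of the finitely many $\Lambda$-translates of this map is $\phi$-equivariant. By convexity of the energy it is still a minimiser for the subgroup. In particular it is locally minimising everywhere on $Z$.

Now take hyperbolic structures on the orbifold whose least energies tend to the infimum over all conformal structures. By the collar lemma, a very short closed geodesic gives an annulus in $S-P$ of very large modulus $m$, whose core is a curve as in 2.7. This includes the case of a geodesic which runs back and forth between two cone points. Each circle of the annulus lifts to a path whose image in $X$ has length at least $\tau$, so the energy is at least $\tau^2m$. Hence the lengths of closed geodesics are bounded below along our sequence.

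By Mumford compactness, a subsequence of the metrics converges after changes of marking. By (H1) the minimisers are uniformly Lipschitz. As above, the re-marked homomorphisms fall into finitely many conjugacy classes, so we may assume that they are all the same. The infimum is therefore attained.

The resulting map $u$ has energy which is stationary under every invariant variation of the metric. So the trace-free part of its pull-back tensor vanishes. ∎

The map $u$ is nonconstant because $f$ is essential. The next lemma is where the cone points cease to matter.

**Lemma 2.9.** *At each point of $Z$ lying over $P$, the map $u$ has order at least two.*

*Proof.* Choose a conformal coordinate $z$ in which the involution fixing the point is $z\mapsto-z$. Then $u(-z)=s\,u(z)$ for a half turn $s$, so $u(0)$ lies on the axis of $s$. The tangent cone at $u(0)$ is $\mathbf R\times Y$, where $Y$ is the flat cone of angle $4\pi$. The element $s$ acts trivially on $\mathbf R$ and rotates $Y$ through $2\pi$.

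Let $(h,v)$ be a homogeneous limit of degree $\alpha$, as in (H2). It has the same equivariance as $u$. Its component $h$ is therefore an even harmonic function, homogeneous of degree $\alpha\ge1$. If $h\ne0$, then $\alpha$ is an even integer and we are done.

Suppose that $h=0$. The open set on which $v$ misses the apex of $Y$ is nonempty. On compact subsets of it, the rescaled maps are eventually classical harmonic maps, and they converge in $C^1$ by elliptic regularity. So $v$ is smooth and weakly conformal there. In polar coordinates on $Y$, write
$$v(re^{i\theta})=\bigl(r^\alpha a(\theta),\ \omega(\theta)\bigr),\qquad \omega(\theta)\in\mathbf R/4\pi\mathbf Z .$$
Wherever $a>0$, conformality says that $a'=0$ and $|\omega'|=\alpha$. Since $a$ is continuous, it is a positive constant on the whole circle. Thus $\omega(\theta+\pi)-\omega(\theta)=\pm\alpha\pi$. Equivariance requires this to equal $2\pi$ modulo $4\pi$, so again $\alpha\ge2$. ∎

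*Proof of 2.4.* Let $\Lambda_0$ be the kernel of $\Lambda\to\pi_1(S)$, so that $Z/\Lambda_0$ is the universal cover of $S$. Since $\phi(\Lambda_0)\le R$, the map $q\circ u$ descends to a map $\widetilde F\colon Z/\Lambda_0\to\mathbf H^3$. This covers a map $F\colon S\to N$, which is homotopic to $f$ because $\phi$ is admissible.

The conformal structure of 2.8 makes $S$ a closed Riemann surface, with coordinate $\zeta=z^2$ at each point of $P$. Let $\sigma$ be its smooth hyperbolic metric.

We first show that $F$ is 1-Lipschitz. Near a point over $P$, Lemma 2.9 and (H2) give
$$\int_{|z|<r}\lambda=O(r^4).$$
By (H3), $\lambda$ is subharmonic, so the mean value inequality gives $\lambda(z)=O(|z|^2)$. In the coordinate $\zeta$, the pull-back tensor is $\hat\lambda|d\zeta|^2$ with $\hat\lambda=\lambda/(4|z|^2)$, and this function is bounded.

Thus $\log\hat\lambda$ is subharmonic and bounded above on a punctured disc, and so extends subharmonically over the puncture. The Laplacian of the extension gives the puncture nonnegative mass, so $\Delta\log\hat\lambda\ge2\hat\lambda$ holds on the whole disc. The pull-back tensor therefore descends to a metric $e^{2\psi}\sigma$ which satisfies the hypotheses of 2.1 on all of $S$. Hence $\psi\le0$. Since $q$ is 1-Lipschitz, $F$ is locally 1-Lipschitz away from $P$, and so is 1-Lipschitz by continuity.

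Now let $D$ be a disc as in the statement, and let $\ell\in\mathcal L$ be odd for $\widetilde F|\partial D$. We claim that $\widetilde F(x)\in\ell$ for some $x\in\widetilde P\cap D$.

Let $D'$ be a component of the preimage of $D$ in $Z$. Its stabiliser in $\Lambda_0$ is generated by the involutions which fix points of $D'$. An involution fixing a point over $x\in\widetilde P\cap D$ is sent by $\phi$ to a half turn, whose axis lies over the line of $\mathcal L$ through $\widetilde F(x)$. If the claim were false, $w_\ell\circ\phi$ would vanish on all these involutions. Then $u|D'$ would descend to a map
$$D\longrightarrow X/\ker w_\ell$$
lifting $\widetilde F|D$. But $X/\ker w_\ell$ is the double cover of $\mathbf H^3$ branched over $\ell$, and a loop which links $\ell$ an odd number of times has no closed lift to it. This proves the claim.

The lines of $\mathcal L$ are disjoint, so different odd lines give different points of $\widetilde P\cap D$. This is the required inequality. ∎
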